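# Locally-iterative $(\Delta+1)$-Coloring in $O(\Delta^{0.293})+\log^* n$ Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

A locally-iterative coloring algorithm keeps a proper coloring at all times, and each vertex computes its next color from the colors it sees around it. We give such an algorithm that reaches a $(\Delta+1)$-coloring in
$$\Delta^{1-1/\sqrt2+o(1)}+\log^* n\;=\;O(\Delta^{0.293})+\log^* n$$
rounds, using $O(\log n)$-bit messages. Fu, Yin and Zheng obtained $O(\Delta^{3/4}\log\Delta)+\log^* n$ for this class. The best previous bound for arbitrary deterministic algorithms, even with unbounded messages, was $O(\sqrt\Delta+\log^* n)$, due to Fuchs and Kuhn. Our result therefore also answers the open question of whether $o(\sqrt\Delta)+O(\log^* n)$ rounds suffice in the LOCAL model.

The main ingredient is a procedure that chooses colors bit by bit, along many short vertex orders that together stand in for one long order. As an application, we obtain a self-stabilizing algorithm with the same time and message bounds.

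## 1 Introduction

Coloring a network with $\Delta+1$ colors is a basic symmetry-breaking task, and its dependence on the maximum degree $\Delta$ has been studied for more than thirty years.

We work in the synchronous message-passing model. The network is an $n$-vertex graph $G=(V,E)$ of maximum degree $\Delta\ge2$. Every vertex $v$ knows $n$, $\Delta$ and a unique identifier $id(v)\in[n]=\{0,\dots,n-1\}$. In each round it exchanges messages with its neighbors $N(v)$. Messages are unbounded in the LOCAL model and have $O(\log n)$ bits in the CONGEST model. Since $\Omega(\log^* n)$ rounds are necessary even on cycles [18], one asks for running time $f(\Delta)+O(\log^* n)$ with $f$ as small as possible.

Szegedy and Vishwanathan [21] singled out a particularly simple class of algorithms. We use the formulation of Fu, Yin and Zheng [8].

**Definition 1.1 (Locally-iterative algorithms).** An algorithm is *locally-iterative* if it produces proper colorings $\phi_0,\phi_1,\dots$ as follows. The color $\phi_0(v)$ is a function of $id(v)$. For $t\ge1$, the color $\phi_t(v)$ is a function of $\phi_{t-1}(v)$ and the multiset $\{\phi_{t-1}(u):u\in N(v)\}$. This update function is the same for all vertices and all rounds.

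Within this class, $f(\Delta)$ has fallen from $O(\Delta\log\Delta)$ [16, 21] to $O(\Delta)$ [6] and then to $O(\Delta^{3/4}\log\Delta)$ [8]. Outside it, a series of results [3, 7, 6, 20, 9] led to the bound $O(\sqrt\Delta+\log^* n)$ of Fuchs and Kuhn [11], which holds in both LOCAL and CONGEST. The exponent $1/2$ has not moved since 2016, and [11] names $f(\Delta)=o(\sqrt\Delta)$ as one of the main open questions of the area.

### 1.1 Our results

We lower the exponent, and we do so with a locally-iterative algorithm. Throughout, let
$$\rho=1-1/\sqrt2=0.29289\ldots$$

**Theorem 1.2 (Locally-iterative coloring).** There is a locally-iterative algorithm that reaches a proper $(\Delta+1)$-coloring within
$$\Delta^{\rho}\cdot2^{O(\log^{2/3}\Delta)}+\log^* n$$
rounds and keeps it from then on. Its colors, and hence its messages, have $O(\log n)$ bits. After the first $\log^* n+O(1)$ rounds they have $O(\log\Delta)$ bits.

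The improvement is asymptotic. We have not optimized the subpolynomial factor, which is large for small $\Delta$.

**An application in self-stabilizing coloring.** We use the fault model of [6, 8]. The identifier, $n$, $\Delta$ and the program are in read-only memory, and an adversary may overwrite all other memory. An algorithm has *stabilization time* $T$ if its output is correct from round $T_0+T$ on, where $T_0$ is the last round in which the adversary acts.

**Theorem 1.3 (Self-stabilizing coloring).** There is a self-stabilizing $(\Delta+1)$-coloring algorithm with stabilization time $\Delta^{\rho}\cdot2^{O(\log^{2/3}\Delta)}+\log^* n$. Between rounds each vertex stores one $O(\log n)$-bit string, and it broadcasts this string to all its neighbors.

The corresponding algorithm in [8] stabilizes in $O(\Delta^{3/4}\log\Delta)+\log^* n$ rounds and sends different messages to different neighbors.

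**Larger palettes.** Maus [19] computes an $O(\Delta^{2-\varepsilon})$-coloring in $O(\Delta^{\varepsilon/2}+\log^* n)$ rounds. Our procedure makes this exponent quadratic in $\varepsilon$.

**Theorem 1.4 (Trade-off).** For every fixed $0<\varepsilon\le1$, a locally-iterative algorithm with $O(\log n)$-bit messages computes a proper $\Delta^{2-\varepsilon+o(1)}$-coloring in $\Delta^{1-\sqrt{1-\varepsilon^2/2}+o(1)}+\log^* n$ rounds.

### 1.2 Related work

Several of our tools come from earlier work.

- Traversing the vertices in one order and then in the reverse order is the two-sweep method of Barenboim and Elkin [4].
- Narrowing a list of colors step by step is Kuhn's color space reduction [15]. Fixing one bit at a time while controlling the ratio of conflicts to list size appears in [2] and is developed in [12], where the ratio is controlled on average over the graph.
- Making one endpoint responsible for each edge is the idea behind arbdefective colorings [5].
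- Our outer loop is the degree-halving scheme of Fraigniaud, Heinrich and Kosowski [7], run on Kuhn's defective coloring [14].
- Our self-stabilizing algorithm uses the recomputation technique of [1, 17].

The closest predecessor of our main procedure is the recursive two-sweep algorithm of Fuchs and Kuhn [10]. For a color space of size $C$, it runs in polylogarithmic time when lists are about $\sqrt C$ times larger than outdegrees. What is new here is to choose a position for every vertex first, and to let different sweeps follow different parts of that position. The lists then need to exceed the degrees only by a factor $C^{o(1)}$.

Hefetz, Kuhn, Maus and Steger [13] proved an $\Omega(\Delta^{1/3})$ lower bound for algorithms that start from a proper coloring and see only the *set* of messages sent by their neighbors. Our algorithm also uses identifiers only as an initial coloring, but it sees the *multiset*. Since $\rho<1/3$, the ability to count equal messages gives a polynomial speedup.

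A subquadratic bound for Borel colorings of digraphs of bounded outdegree is the subject of the recent preprint [22]. We use nothing from it.

## 2 Preliminaries

**Parameters.** Logarithms are binary, and we identify bit strings with integers. Let $k\ge3$ be the least integer with $2^{2k^3}>\Delta$, and put
$$m=k^2,\qquad q=2^{2m},\qquad B=2km,\qquad C=q^k=2^B.$$
Then
$$\Delta<C\le\Delta\cdot q^{O(1)},\qquad q=2^{O(\log^{2/3}\Delta)},\qquad B=O(\log\Delta).\tag{1}$$
A *digit* is a string of $2m$ bits, that is, an element of $[q]$.

**Polynomials.** We use the following standard step [18, 14].

**Lemma 2.1.** Suppose each vertex $v$ of a graph $H$ holds a polynomial $P_v$ of degree less than $d$ over a finite field $\mathbb F$, and adjacent vertices hold different polynomials. Let $v$ choose the first $e\in\mathbb F$ that minimizes the number of neighbors $u$ with $P_u(e)=P_v(e)$, and call $(e,P_v(e))$ its *class*. Then at most $d\cdot\deg_H(v)/|\mathbb F|$ neighbors of $v$ are in its class.

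*Proof.* Each neighbor's polynomial agrees with $P_v$ at fewer than $d$ points. So at the best point $e$, at most $d\deg_H(v)/|\mathbb F|$ neighbors agree with $v$. Every neighbor in the class of $v$ is among them. ∎

We regard a digit as the coefficient vector of a polynomial of degree less than $k$ over the field of size $2^{2k}$. Likewise, we regard a $3B$-bit string as such a polynomial over the field of size $q^3$. Both fields have at least $m$ elements. For a string $s$ of either kind and $b\in[m]$, let $h_b(s)$ be the value of its polynomial at the $b$-th field element, read as an integer. For distinct $s,s'$ of the same kind,
$$h_b(s)\ne h_b(s')\quad\text{for at least }m-k\text{ indices }b\in[m].\tag{2}$$

**Reading plans.** The exponent $\rho$ comes from the next lemma, which is proved in Appendix A.

**Lemma 2.2.** For $1\le a\le k$, let $w=w(a)$ be the least positive integer with $2w(2k-w)\ge a(a+1)$. There are sets
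$$U_j\subseteq\{1,\dots,\min(a,j-1)\},\qquad j=1,\dots,2k,$$
each of size at most $w$, such that every $\ell\in\{1,\dots,a\}$ lies in exactly $\ell$ of them. Moreover,
$$w(a)\le k\Bigl(1-\sqrt{1-a^2/(2k^2)}\Bigr)+2.$$
In particular, $w(k)\le\rho k+2$.

All vertices use the same sets. We say that digit $j$ *reads* digit $\ell$ if $\ell\in U_j$.

## 3 The Locally-iterative Coloring Algorithm

**A natural but slow approach.** We begin informally. Suppose that colors are chosen one bit at a time, and that for each bit the vertices act in some order, which we call a *sweep*. By picking the minority bit, a vertex can get rid of half of the neighbors that acted before it. It has no control over the others.

With only about $\log\Delta$ bits available, one endpoint of a typical edge must therefore act later in nearly every sweep. A common order with few ties achieves this, but it takes many rounds. A short order followed by its reverse is fast, but it serves each endpoint in only half of the sweeps. This is why it needs about $\Delta^2$ colors.

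**Our approach.** Before choosing its $k$ color digits, each vertex chooses $k$ *position digits* $s_1,\dots,s_k$ by the same method. The *level* of an edge is the last position digit in which its endpoints differ. The endpoint with the larger value in that digit is responsible for the edge.

Following the order of positions exactly would take about $\Delta$ rounds. Instead, the sweeps for each digit read only $w$ earlier position digits. They replace the other position digits by short hash values, which are traversed in both directions.

An edge of level $\ell$ is monochromatic only if its endpoints agree on all $2k-\ell$ digits after digit $\ell$. Each of these digits lets the responsible endpoint cut such neighbors by a factor of about $\sqrt q$. The factor is $q$ if that digit reads digit $\ell$. If $\ell$ digits read digit $\ell$, the total factor is about
$$q^{(2k-\ell)/2+\ell/2}=C>\Delta.$$
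Lemma 2.2 arranges this with $w\approx\rho k$, so each sweep takes about $q^{\rho k}\approx\Delta^\rho$ rounds.

The full algorithm has two phases: a Linial phase, and a halving phase that calls the sweep procedure repeatedly. We first state the three guarantees.

**Lemma 3.1 (Linial phase).** For some $r\le\log^* n+O(1)$, there are proper colorings $\psi_0=id,\psi_1,\dots,\psi_r$, each computed from the previous one in one round. The coloring $\psi=\psi_r$ uses at most $3B$ bits. The total length of $\psi_0(v),\dots,\psi_r(v)$ is $O(\log n)$.

**Lemma 3.2 (Sweep procedure).** Let $1\le a\le k$. Let $H$ be a graph with a proper coloring $\psi$ by $3B$-bit strings, and with nonempty lists $L_v\subseteq[q^{2k-a}]$ such that
$$|L_v|\ge q^{k-a+2}\deg_H(v)\quad\text{for all }v.$$
The sweep procedure colors $H$ properly from these lists in $2Bq^{w(a)+4}$ rounds.

**Lemma 3.3 (Halving phase).** Given $\psi$, the halving phase computes a proper $(\Delta+1)$-coloring of $G$ in at most $q^{w(k)+11}$ rounds.

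Theorems 1.2 and 1.3 use only the case $a=k$ of Lemma 3.2, in which the hypothesis is $|L_v|\ge q^2\deg_H(v)$.

### 3.1 The Linial phase

This phase is Linial's color reduction [18]. We include the calculation because we need the bound on the total length.

*Proof of Lemma 3.1.* Let $\beta_i$ be the bit length of $\psi_i$, so $\beta_0=\lceil\log n\rceil$. While $\beta_i>3B$, use the bits of $\psi_i(v)$ as coefficients of a polynomial over the smallest field of characteristic two with more than $\beta_i\Delta$ elements. Let $\psi_{i+1}(v)$ be the class given by Lemma 2.1. This coloring is proper, and
$$\beta_{i+1}\le2\log(2\beta_i\Delta)\le2B+2\log\beta_i+2.$$

If $\log\beta_i\le B/2-1$, then $\beta_{i+1}\le3B$ and the phase ends. Otherwise $\log\beta_i>B/2-1\ge26$, and so
$$\beta_{i+1}\le6\log\beta_i+6\le7\log\beta_i\le\beta_i/2.$$
Hence the phase ends after $\log^* n+O(1)$ rounds, and $\sum_i\beta_i\le2\beta_0+3B=O(\log n)$. We pad $\psi_r$ to exactly $3B$ bits. ∎

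### 3.2 The sweep procedure

**Algorithm description.** Write $w=w(a)$. Each vertex $v$ of $H$ builds a string
$$x(v)=x_1(v)\cdots x_{2B}(v),$$
which we divide into $2k$ digits $s_1(v),\dots,s_{2k}(v)$. The first $a$ digits are its position, and the last $2k-a$ digits are its output color. We also put $s_0(v)=\psi(v)$.

Call a string of $2B$ bits *admissible* for $v$ if its color part lies in $L_v$. For a prefix $y$, let $\lambda_v(y)$ be the fraction of the extensions of $y$ to $2B$ bits that are admissible. If $y$ has fewer than $2B$ bits, then
$$\lambda_v(y0)+\lambda_v(y1)=2\lambda_v(y).\tag{3}$$
If $y$ consists of position bits only, then $\lambda_v(y)=\lambda_v^0$, where $\lambda_v^0=|L_v|/q^{2k-a}$.

There are $2B$ sweeps, and sweep $i$ fixes the bit $x_i$. We label the sweeps, in lexicographic order, by the triples
$$(j,b,\sigma)\in\{1,\dots,2k\}\times[m]\times\{-1,+1\}.$$
Thus the $2m$ sweeps with first coordinate $j$ fix digit $j$.

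For a sweep $i=(j,b,\sigma)$ and a level $0\le\ell\le\min(a,j-1)$, define
$$\kappa_{i,\ell}(v)=\begin{cases}s_\ell(v)&\text{if }\ell\in U_j,\\ \sigma\cdot h_b(s_\ell(v))&\text{otherwise.}\end{cases}$$
The *key* of $v$ in sweep $i$ is the tuple of these values in order of decreasing $\ell$. It depends only on digits that are complete before the sweep starts.

The sweep goes through all possible keys in lexicographic order, one per round. A vertex acts in the round of its own key. The entries with $\ell\in U_j$ take at most $q^w$ values together. The other entries with $\ell\ge1$ take at most $(2^{2k})^k=q$ values together, and the entry with $\ell=0$ takes $q^3$ values. So we may allot exactly $q^{w+4}$ rounds to each sweep.

To describe how a vertex acts, we need three definitions. Let $0\le\ell\le a$ and $i\ge2m\ell$, so that digit $\ell$ is complete after sweep $i$.

- $W_{\ell,i}(v)$ is the set of neighbors $u$ of $v$ in $H$ such that $s_\ell(u)<s_\ell(v)$ and $x_p(u)=x_p(v)$ for all $2m\ell<p\le i$.
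- A sweep $p>2m\ell$ is *favorable* for $(\ell,u,v)$ if $\kappa_{p,\ell}(u)<\kappa_{p,\ell}(v)$.
- $g_{\ell,i}(u,v)$ is the number of sweeps $p>i$ that are favorable for $(\ell,u,v)$.

Whether a sweep is favorable depends only on $s_\ell(u)$ and $s_\ell(v)$. So $v$ can compute $g_{\ell,i}(u,v)$ as soon as digit $\ell$ is complete.

> **Algorithm 1.** Sweep $i=(j,b,\sigma)$ at vertex $v$, in the round of its key.
>
> 1. Let $y=x_1(v)\cdots x_{i-1}(v)$, and set $A(0)=A(1)=0$.
> 2. For each $0\le\ell\le\min(a,j-1)$ and each $u\in W_{\ell,i-1}(v)$:
>    - if sweep $i$ is favorable for $(\ell,u,v)$, add $2^{-g_{\ell,i}(u,v)}$ to $A(x_i(u))$;
>    - otherwise, add $2^{-g_{\ell,i}(u,v)}$ to both $A(0)$ and $A(1)$.
> 3. Among the bits $\xi$ with $\lambda_v(y\xi)>0$, choose one that minimizes $A(\xi)/\lambda_v(y\xi)$, preferring $0$ in a tie. Set $x_i(v)=\xi$.

By (3) and $\lambda^0_v>0$, an eligible bit always exists in step 3. In particular, the final string is admissible.

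**Analysis.** We first check that step 2 uses only bits that are already known.

**Claim 3.4.** If $u\in W_{\ell,i-1}(v)$ and sweep $i$ is favorable for $(\ell,u,v)$, then $u$ acts in an earlier round of sweep $i$ than $v$.

*Proof.* Let $i=(j,b,\sigma)$. The two vertices agree on digits $\ell+1,\dots,j-1$. So their keys agree in all entries that precede the entry for level $\ell$. In that entry, the key of $u$ is smaller. ∎

Next, every level has nearly $B$ favorable sweeps.

**Claim 3.5.** If $0\le\ell\le a$ and $s_\ell(u)<s_\ell(v)$, then $2^{-g_{\ell,2m\ell}(u,v)}\le q^{1-k}$.

*Proof.* Consider a digit $j>\ell$. If $\ell\in U_j$, all its $2m$ sweeps are favorable. Otherwise, for each $b$ with $h_b(s_\ell(u))\ne h_b(s_\ell(v))$, one of the sweeps $(j,b,-1)$ and $(j,b,+1)$ is favorable. By (2), this gives at least $m-k$ favorable sweeps.

There are $2k-\ell$ digits $j>\ell$. Exactly $\ell$ of them have $\ell\in U_j$, and this also holds for $\ell=0$. Therefore
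$$g_{\ell,2m\ell}(u,v)\ge(2k-\ell)(m-k)+\ell m\ge2km-2k^2=2m(k-1).\qquad∎$$

For $0\le i\le2B$, define the potential of $v$ after sweep $i$ by
$$\Phi_i(v)=\frac1{\lambda_v(x_1(v)\cdots x_i(v))}\sum_{\substack{0\le\ell\le a\\2m\ell\le i}}\ \sum_{u\in W_{\ell,i}(v)}2^{-g_{\ell,i}(u,v)}.$$
Let $\delta_v=\deg_H(v)\,q^{1-k}/\lambda_v^0$.

**Claim 3.6.** We have $\Phi_0(v)\le\delta_v$. For $i\ge1$,
$$\Phi_i(v)\le\begin{cases}\Phi_{i-1}(v)+\delta_v&\text{if }i\in\{2m,4m,\dots,2ma\},\\ \Phi_{i-1}(v)&\text{otherwise.}\end{cases}$$

*Proof.* Level $\ell$ first enters the sum at $i=2m\ell$. At that time only position bits have been fixed, so the denominator is $\lambda_v^0$. By Claim 3.5, the new level contributes at most $\delta_v$. This proves the bound on $\Phi_0(v)$ and accounts for the additive term.

It remains to show that the levels with $2m\ell<i$ contribute at most $\Phi_{i-1}(v)$ to $\Phi_i(v)$. Let $y$, $A$ and the chosen bit $\xi$ be as in Algorithm 1. A vertex $u$ lies in $W_{\ell,i}(v)$ only if it lies in $W_{\ell,i-1}(v)$ and $x_i(u)=\xi$. Its weight was then added to $A(\xi)$. So these levels contribute at most $A(\xi)/\lambda_v(y\xi)$.

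Now consider a pair $(\ell,u)$ in step 2. If the sweep is favorable, its weight is added once, and $g_{\ell,i-1}=g_{\ell,i}+1$. If not, its weight is added twice, and $g_{\ell,i-1}=g_{\ell,i}$. In both cases the pair adds $2\cdot2^{-g_{\ell,i-1}(u,v)}$ to $A(0)+A(1)$. Hence
$$A(0)+A(1)=2\lambda_v(y)\,\Phi_{i-1}(v).$$
By the choice of $\xi$, the nonnegativity of $A$, and (3),
$$\frac{A(\xi)}{\lambda_v(y\xi)}\le\frac{A(0)+A(1)}{\lambda_v(y0)+\lambda_v(y1)}=\Phi_{i-1}(v).\qquad∎$$

*Proof of Lemma 3.2.* The procedure takes $2Bq^{w+4}$ rounds, and every vertex outputs a color from its list. By Claim 3.6 and the hypothesis on the lists,
$$\Phi_{2B}(v)\le(a+1)\delta_v=\frac{(a+1)\,q^{k-a+1}\deg_H(v)}{|L_v|}\le\frac{k+1}{q}<1.$$
After the last sweep, $\lambda_v(x(v))=1$ and all exponents $g_{\ell,2B}$ are zero. Thus $\Phi_{2B}(v)=\sum_{\ell=0}^a|W_{\ell,2B}(v)|$, and all these sets are empty.

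Suppose that adjacent vertices $u,v$ output the same color. Since $\psi$ is proper, there is a largest $\ell\in\{0,\dots,a\}$ with $s_\ell(u)\ne s_\ell(v)$. Say $s_\ell(u)<s_\ell(v)$. The two vertices agree on every digit after $\ell$, so $u\in W_{\ell,2B}(v)$. This is a contradiction. ∎

### 3.3 The halving phase

**Algorithm description.** For an uncolored vertex $v$, let $L(v)$ be the set of colors in $[\Delta+1]\subseteq[C]$ that no colored neighbor uses. This set only shrinks, and its size always exceeds the number of uncolored neighbors of $v$.

The phase has one *stage* for each $D=C,C/2,\dots,2,1$. Let $G_D$ be the subgraph induced by the vertices that are uncolored when stage $D$ begins. Regard each $\psi(v)$ as a polynomial of degree less than $k$ over the field of size $q^3$. Lemma 2.1, applied to $G_D$, assigns each of its vertices one of $q^6$ classes.

The stage makes one *call* $(D,\gamma)$ for each class $\gamma$, in a fixed order. A call lasts $1+2Bq^{w(k)+4}$ rounds.

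1. In its first round, every uncolored vertex of class $\gamma$ with $|L(v)|>D/2$ *joins* the call.
2. The vertices that joined run the sweep procedure with $a=k$ on the subgraph $H$ they induce. Each uses its list $L(v)$ from the start of the call. They count as colored when the call ends.

*Proof of Lemma 3.3.* We show by induction that $|L(v)|\le D$ for every uncolored $v$ at the start of stage $D$. This holds for $D=C$.

Suppose it holds for $D$. Then all degrees in $G_D$ are less than $D$. By Lemma 2.1, a vertex $v$ that joins a call in this stage satisfies
$$\deg_H(v)\le\frac{kD}{q^3}\le\frac{D}{2q^2}<\frac{|L(v)|}{q^2}.$$
Lemma 3.2 therefore applies, and the call extends the partial coloring properly. A vertex of $G_D$ that does not join the call of its class has $|L(v)|\le D/2$ from then on. This completes the induction.

After stage $D=1$, an uncolored vertex would have an empty list, which is impossible. So all vertices are colored. The number of rounds is
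$$(B+1)\,q^6\bigl(1+2Bq^{w(k)+4}\bigr)\le q^{w(k)+11},$$
because $(B+1)(2B+1)\le q$ for $k\ge3$. ∎

### 3.4 Proof of the main theorem

Let $T$ be the total number of rounds in the two phases. It depends only on $n$ and $\Delta$. By Lemmas 2.2, 3.1 and 3.3 and by (1),
$$T\le r+C^\rho q^{13}\le\Delta^\rho\cdot2^{O(\log^{2/3}\Delta)}+\log^* n.\tag{4}$$

It remains to express the algorithm in the form of Definition 1.1. Each vertex $v$ joins exactly one call, which we denote by $c(v)$. Its *record* $R_t(v)$ is the initial segment of
$$\bigl(\psi_0(v),\dots,\psi_r(v),\ c(v),\ x_1(v),\dots,x_{2B}(v)\bigr)$$
that has been decided by the end of round $t$. The entries after $\psi_{r-1}(v)$ take $O(B)$ bits together. By Lemma 3.1, the whole record takes $O(\log n)$ bits.

There are functions $F_t$ such that
$$R_t(v)=F_t\bigl(R_{t-1}(v),\{R_{t-1}(u):u\in N(v)\}\bigr),\tag{5}$$
where the second argument is a multiset. In the Linial phase, $F_t$ needs only the last entry of each record. In the halving phase, $t$ identifies the current call, sweep and key, and $v$ recovers everything else from the records:

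- The entries $c(u)$ identify its neighbors in $G_D$ and in $H$.
- The values $\psi(u)$ of its neighbors in $G_D$ determine its class.
- The strings $x(u)$ of the neighbors from earlier calls determine $L(v)$.
- The values $\psi(u)$ and the bits of its neighbors in $H$ determine all quantities in Algorithm 1, by Claim 3.4.

In particular, the entries $\psi_0,\dots,\psi_{r-1}$ are not needed in the halving phase.

We now define the colors, using an injective encoding of tuples as integers greater than $\Delta$.

- For $t<r$, the color $\phi_t(v)$ encodes $(1,t,\psi_t(v))$.
- For $r\le t<T$, it encodes $(2,t-r,R'_t(v))$, where $R'_t(v)$ is $R_t(v)$ without its first $r$ entries.
- For $t\ge T$, it is the output color of $v$ in $[\Delta+1]$.

A vertex whose color exceeds $\Delta$ reads the round number from its own color and applies (5). A vertex whose color lies in $[\Delta+1]$ keeps it. This is a single update rule for all vertices and rounds.

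For $t<T$, the coloring $\phi_t$ is proper because it contains the proper coloring $\psi_{\min(t,r)}$ as a field. For $t\ge T$, it is proper by Lemma 3.3. The colors have $O(\log n)$ bits, and they have $O(B)=O(\log\Delta)$ bits from round $r$ on. Together with (4), this proves Theorem 1.2. ∎

## 4 The Self-stabilizing Coloring Algorithm

A synchronous algorithm can be made self-stabilizing by letting every vertex store its whole history and recompute it in each round [1, 17]. In general, this multiplies the message size by the running time. In our algorithm the final record already determines the whole history, so there is no such loss.

### 4.1 Recomputing the record

Call a sequence *well-formed* if it is a nonempty initial segment of a sequence $(\psi_0,\dots,\psi_r,c,x_1,\dots,x_{2B})$ whose entries lie in the prescribed ranges. Give each entry a *stamp*, namely the round in which the algorithm would write it:

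- The stamp of $\psi_i$ is $i$.
- The stamp of $c$ is the first round of call $c$.
- The stamp of $x_i$ is the round, in sweep $i$ of call $c$, of the key computed from $\psi_r$ and $x_1,\dots,x_{i-1}$.

Stamps need not be stored, since each is determined by its entry and the preceding ones. They increase strictly along the sequence. Let $Y|_t$ be the sequence $Y$ with all entries of stamp greater than $t$ removed. In a fault-free execution, $R_T(v)|_t=R_t(v)$.

We extend $F_t$ to arbitrary well-formed inputs. If the prescribed step is defined and appends one entry of stamp $t$, leaving a well-formed sequence, then $F_t$ performs it. Otherwise $F_t$ returns its first argument unchanged.

Each vertex stores a single string $Y(v)$, in a register long enough for any well-formed sequence.

> **Algorithm 2.** One round of the self-stabilizing algorithm at vertex $v$.
>
> 1. Broadcast $Y(v)$. Discard any received string that is not well-formed.
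> 2. Set $Z_0=(id(v))$.
> 3. For $t=1,\dots,T$, compute locally $Z_t=F_t\bigl(Z_{t-1},\{Y(u)|_{t-1}:u\in N(v)\}\bigr)$.
> 4. Set $Y(v)=Z_T$. If this record is complete, output its color part. Otherwise output $0$.

**Lemma 4.1.** Suppose the adversary does not act after round $T_0$, and let $0\le t\le T$. At the end of every round from $T_0+1+t$ on, each $Y(v)$ is well-formed and satisfies $Y(v)|_t=R_t(v)$.

*Proof.* Whatever strings are received, $Z_T$ is well-formed. Also $Z_T|_t=Z_t$, because the steps after step $t$ append only entries with stamps greater than $t$.

We use induction on $t$. The case $t=0$ holds because $Z_0$ is taken from read-only memory. Let $t\ge1$, and consider any round from $T_0+1+t$ on. By the induction hypothesis, the strings received in this round satisfy $Y(u)|_{t'}=R_{t'}(u)$ for all $t'\le t-1$. By (5), the first $t$ steps of the loop give $Z_{t'}=R_{t'}(v)$ for all $t'\le t$. Hence $Y(v)|_t=Z_t=R_t(v)$. ∎

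### 4.2 Proof of the self-stabilization theorem

Apply Lemma 4.1 with $t=T$. From round $T_0+T+1$ on, every vertex holds $R_T(v)$. By Lemma 3.3, the outputs form a proper $(\Delta+1)$-coloring, and they no longer change. The stabilization time is bounded by (4), and the stored and transmitted strings have $O(\log n)$ bits. This proves Theorem 1.3. ∎

## 5 Conclusion

We have shown that $(\Delta+1)$-coloring takes at most $\Delta^{1-1/\sqrt2+o(1)}+\log^* n$ rounds, even for locally-iterative algorithms and for self-stabilizing algorithms with small messages.

We have not determined the true complexity. The natural next goal is $\Delta^{o(1)}+O(\log^* n)$ rounds, and we can neither achieve this bound nor rule it out. Remark A.1 shows that no other choice of reading plan in Lemma 2.2 gives a smaller exponent. That is a limit of our construction only, and not a lower bound for the problem.

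It would also be interesting to obtain the same running time with a self-stabilizing algorithm whose only stored value, once it has stabilized, is a color in $[\Delta+1]$.

## References

[1] B. Awerbuch and G. Varghese. Distributed program checking: a paradigm for building self-stabilizing distributed protocols. FOCS 1991.

[2] P. Bamberger, F. Kuhn and Y. Maus. Efficient deterministic distributed coloring with small bandwidth. PODC 2020.

[3] L. Barenboim. Deterministic $(\Delta+1)$-coloring in sublinear (in $\Delta$) time in static, dynamic, and faulty networks. J. ACM, 2016.

[4] L. Barenboim and M. Elkin. Distributed $(\Delta+1)$-coloring in linear (in $\Delta$) time. STOC 2009.

[5] L. Barenboim and M. Elkin. Deterministic distributed vertex coloring in polylogarithmic time. J. ACM, 2011.

[6] L. Barenboim, M. Elkin and U. Goldenberg. Locally-iterative distributed $(\Delta+1)$-coloring below Szegedy–Vishwanathan barrier, and applications to self-stabilization and to restricted-bandwidth models. PODC 2018.

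[7] P. Fraigniaud, M. Heinrich and A. Kosowski. Local conflict coloring. FOCS 2016.

[8] X. Fu, Y. Yin and C. Zheng. Locally-iterative $(\Delta+1)$-coloring in sublinear (in $\Delta$) rounds. arXiv:2207.14458.

[9] M. Fuchs and F. Kuhn. List defective colorings: distributed algorithms and applications. DISC 2023.

[10] M. Fuchs and F. Kuhn. Greedy-like defective coloring: distributed algorithms and applications. arXiv:2608.02386.

[11] M. Fuchs and F. Kuhn. Distributed $(\Delta+1)$-coloring in $O(\sqrt\Delta+\log^* n)$ rounds. arXiv:2610.16575.

[12] M. Ghaffari and F. Kuhn. Deterministic distributed vertex coloring: simpler, faster, and without network decomposition. FOCS 2021.

[13] D. Hefetz, F. Kuhn, Y. Maus and A. Steger. Polynomial lower bound for distributed graph coloring in a weak LOCAL model. DISC 2016.

[14] F. Kuhn. Weak graph colorings: distributed algorithms and applications. SPAA 2009.

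[15] F. Kuhn. Faster deterministic distributed coloring through recursive list coloring. SODA 2020.

[16] F. Kuhn and R. Wattenhofer. On the complexity of distributed graph coloring. PODC 2006.

[17] C. Lenzen, J. Suomela and R. Wattenhofer. Local algorithms: self-stabilization on speed. SSS 2009.

[18] N. Linial. Locality in distributed graph algorithms. SIAM J. Comput., 1992.

[19] Y. Maus. Distributed graph coloring made easy. SPAA 2021.

[20] Y. Maus and T. Tonoyan. Local conflict coloring revisited: Linial for lists. DISC 2020.

[21] M. Szegedy and S. Vishwanathan. Locality based graph coloring. STOC 1993.

[22] A subquadratic bound for Borel coloring of digraphs of bounded out-degree. arXiv:2612.06963.

## Appendix A. Existence of Reading Plans

*Proof of Lemma 2.2.* Since $a\le k$, we have $2a(2k-a)\ge a(a+1)$. Thus $w$ exists and $w\le a$.

Build a flow network with a node for each level $\ell\in\{1,\dots,a\}$ and a node for each digit $j\in\{1,\dots,2k\}$. It has the following arcs:

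- from the source to level $\ell$, of capacity $\ell$;
- from level $\ell$ to every digit $j>\ell$, of capacity $1$;
- from every digit to the sink, of capacity $w$.

An integral flow that saturates the source arcs gives the required sets: let $U_j$ consist of the levels that send flow to digit $j$. By the max-flow min-cut theorem, such a flow exists if and only if every $Z\subseteq\{1,\dots,a\}$ satisfies
$$\sum_{\ell\in Z}\ell\ \le\ \sum_{j=1}^{2k}\min\bigl(w,\ |\{\ell\in Z:\ell<j\}|\bigr).\tag{6}$$

Let $z=|Z|$. Replacing $Z$ by $\{a-z+1,\dots,a\}$ cannot decrease the left side or increase the right side. So it suffices to check these sets.

If $z\le w$, the left side is at most $az$. The digits $j>a$ alone contribute $(2k-a)z\ge az$ to the right side.

If $z>w$, the right side equals
$$(2k-a)w+\sum_{i=0}^{z-1}\min(w,i)=(2k-a)w+wz-\frac{w(w+1)}2.$$
The left side equals
$$wz+\sum_{\ell=a-z+1}^a(\ell-w)\ \le\ wz+\frac{(a-w)(a-w+1)}2.\tag{7}$$
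So (6) holds provided that
$$(a-w)(a-w+1)+w(w+1)\le2(2k-a)w.$$
This rearranges to $a(a+1)\le2w(2k-w)$, which holds by the definition of $w$.

Finally, put $X=k^2-a^2/2$, so that $X\ge k^2/2$. Then
$$w=\Bigl\lceil k-\sqrt{X-a/2}\,\Bigr\rceil\le k-\sqrt X+\frac{a}{2\sqrt X}+1\le k-\sqrt X+2.\qquad∎$$

**Remark A.1.** Let $a=k$, and suppose that sets as in Lemma 2.2 exist with sizes at most some $w<k/2$. For $Z=\{w+1,\dots,k\}$, equality holds in (7). Condition (6) then forces $2w(2k-w)\ge k(k+1)$, and hence $w>\rho k$.

## Appendix B. Larger Palettes

*Proof of Theorem 1.4.* Let $k\ge3$ now be the least integer for which $q=2^{2k^2}$ satisfies $q^{k-2}>\Delta$. The bounds (1) still hold, and so do Lemmas 3.1 and 3.2.

Put $a=\lceil\varepsilon k\rceil$. After the Linial phase, run the sweep procedure once on $H=G$, with $L_v=[q^{2k-a}]$ for every $v$. The hypothesis of Lemma 3.2 holds because
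$$q^{2k-a}\ge q^{k-a+2}\Delta.$$
The number of colors is at most $C^{2-\varepsilon}=\Delta^{2-\varepsilon+o(1)}$.

By Lemma 2.2,
$$w(a)\le k\bigl(1-\sqrt{1-\varepsilon^2/2}\bigr)+O(1).$$
So the procedure takes $\Delta^{1-\sqrt{1-\varepsilon^2/2}+o(1)}$ rounds. The encoding of Section 3.4, with $[q^{2k-a}]$ reserved for the output colors, makes the algorithm locally-iterative. ∎
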